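\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}
\hypersetup{hidelinks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CStr}{\mathfrak{C}Str}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Higher Giroux torsion]{Higher Giroux torsion: spaces of tight contact structures on fibered $3$-manifolds}
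\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $M$ be a closed $3$-manifold that fibers over the circle with fiber of genus $g\geq 2$. We construct a map from the free loop space of $\NS^{2g-1}$ to the space of tight contact structures on $M$. It is null-homotopic as a map to plane fields. We prove that it is injective on homotopy groups up to degree $4g-5$ and on all rational homotopy groups, and that it detects torsion in infinitely many degrees. For $g=1$ the invariant underlying this map is Giroux torsion.

As a consequence, the contactomorphism group of the contact structure approximating the fibration has infinitely many non-zero homotopy groups, and its identity component does not have the homotopy type of a finite-dimensional complex. This applies to every closed fibered hyperbolic $3$-manifold, where the identity component of the diffeomorphism group is contractible. In that case every Thurston norm of a fiber in the fibered cone is the degree of a non-zero rational homotopy group of the space of contact structures.
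\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context}

Diffeomorphism groups of aspherical $3$-manifolds are homotopically small. For a closed Haken manifold the identity component is aspherical, by Hatcher and Ivanov \cite{Hat76,Hat83,Iva76}, and for a closed hyperbolic manifold it is contractible, by Gabai \cite{Gab01}. It is a basic question whether contactomorphism groups of tight contact structures behave in the same way. By Gray stability, this is a question about the higher homotopy groups of spaces of contact structures.

The complete computations in the literature point towards a positive answer. Eliashberg and Mishachev \cite{EM21} proved that the tight contact structures on the ball form a contractible space. Fern\'andez, Mart\'inez-Aguinaga and Presas \cite{FMP} extended this to standard handlebodies and to Legendrian circle bundles with boundary, and Fern\'andez and Min \cite{FM23} to many link complements. It is also shown in \cite{FMP} that the tight contact structures on $\NS^1\times\NS^2$ form a copy of the free loop space $L\NS^2$. For other closed manifolds the available information lies mostly in low degrees. There are essential loops of contact structures on torus bundles and circle bundles \cite{GG04,Bou06,GK14,GM17}, Mu\~noz-Ech\'aniz's monopole invariant for families \cite{ME21}, and exotic contactomorphisms of connected sums \cite{FME22}.

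Fibered manifolds are the natural test case. A fibration over the circle with fiber of genus $g\geq1$ can be approximated by tight contact structures \cite{ET98}. For $g=1$ there are infinitely many approximations, distinguished by their Giroux torsion \cite{Kan97,Gir99}. For $g\geq2$ the approximation is unique up to isotopy, by Honda, Kazez and Mati\'c \cite{HKM03} for pseudo-Anosov monodromy and by Vogel \cite{Vog16} in general. Vogel also proves parametric uniqueness results, for certain foliations without closed leaves.

We show that Giroux torsion does not disappear in higher genus. It moves from $\pi_0$ to $\pi_{2g-2}$, and brings with it homotopy groups of spheres in infinitely many degrees. The answer to the question above is therefore negative for every such fibration.

\subsection{Higher Giroux torsion}

Let $M\to\R/\Z$ be a fibration of a closed oriented $3$-manifold, with connected fiber $F$ of genus $g\geq2$, and let $t$ be the coordinate on the base. A \emph{quadratic deformation} of the fibration is a smooth family of $1$-forms $\alpha=(\alpha_\eps)_{\eps\in[0,1]}$ such that
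\[
\alpha_0=dt,\qquad \alpha_\eps\wedge d\alpha_\eps=\eps^2\,\Omega_\eps ,
\]
where $(\Omega_\eps)_{\eps\in[0,1]}$ is a smooth family of positive volume forms. Let $\QQ(M)$ be the space of quadratic deformations, and consider the map
\[
\Theta:\QQ(M)\longrightarrow\CStr(M),\qquad \alpha\mapsto\ker\alpha_1,
\]
to the space of contact structures on $M$.

The derivative of $\alpha_\eps$ at $\eps=0$ is closed on each fiber $F_t$, and its class $c(t)\in H^1(F_t;\R)$ never vanishes. We call $c$ the \emph{Gauss map} of $\alpha$. It gives a weak homotopy equivalence $\QQ(M)\simeq L\NS^{2g-1}$ (Lemma \ref{lem:hprinciple}). Hence
\[
\pi_n(\QQ(M))\cong\pi_n(\NS^{2g-1})\oplus\pi_{n+1}(\NS^{2g-1}),
\]
where the first component is evaluation of $c$ at one fiber and the second summand is its kernel. The image of $\Theta$ lies in a single component $\CStr(M,\xi)$, that of the tight contact structure $\xi$ approximating the fibration. Letting $\eps$ go to $0$ contracts $\Theta$ through plane fields, so every family in its image is formally trivial. Our main result says that these families are essential.

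\begin{theorem}\label{thm:main}
Let $n\geq2$, and let $a=(a',a'')\in\pi_n(\QQ(M))$ satisfy $\Theta_*a=0$ in $\pi_n(\CStr(M,\xi))$. Then
\begin{itemize}
\item[(i)] $a'\in\pi_n(\NS^{2g-1})$ is stably trivial, and
\item[(ii)] if $a'=0$, then $a''\in\pi_{n+1}(\NS^{2g-1})$ is stably trivial.
\end{itemize}
In particular, $\Theta$ is injective on $\pi_n$ for $n\leq 4g-5$, and on rational homotopy groups in all degrees.
\end{theorem}

\begin{remark}
On the $3$-torus, the Gauss map of $dt+\eps(\cos(2\pi kt)\,dx-\sin(2\pi kt)\,dy)$ is a loop in $\R^2\setminus\{0\}$ that winds $k$ times, and $k-1$ is the Giroux torsion. In genus $g$ the winding number is replaced by the degree of a map $\NS^{2g-2}\times\NS^1\to\NS^{2g-1}$.
\end{remark}

\begin{remark}
The families can be chosen arbitrarily $C^\infty$-close to the fibration. So the uniqueness theorems of \cite{HKM03,Vog16} fail in families of dimension $2g-2$, even if the homotopy is allowed to move far from the fibration.
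\end{remark}

\subsection{Contactomorphism groups}

Theorem \ref{thm:main} rules out a contact analogue of the theorems of Hatcher, Ivanov and Gabai.

\begin{theorem}\label{thm:cont}
Let $(M,\xi)$ be as above.
\begin{itemize}
\item[(i)] The groups $\pi_{2g-3}(\Cont(M,\xi))$ and $\pi_{2g-2}(\Cont(M,\xi))$ contain elements of infinite order. For every odd prime $p$, the groups $\pi_{2g+2p-6}(\Cont(M,\xi))$ and $\pi_{2g+2p-5}(\Cont(M,\xi))$ contain elements of order $p$. All these elements are smoothly and formally trivial.
\item[(ii)] The identity component of $\Cont(M,\xi)$ has non-zero rational homology in every degree divisible by $2g-2$.
\item[(iii)] The space $\CStr(M,\xi)$ is not weakly homotopy equivalent to a finite-dimensional CW-complex.
\end{itemize}
\end{theorem}

\subsection{Hyperbolic $3$-manifolds and the Thurston norm}

When $M$ is hyperbolic, all the fibrations in a fibered cone have the same approximating contact structure, and each of them contributes.

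\begin{theorem}\label{thm:cone}
Let $M$ be a closed oriented hyperbolic $3$-manifold, let $\xi$ approximate a fibration of $M$, and let $x$ be the Thurston norm. For every primitive integral class $u$ in the open fibered cone of that fibration, the homotopy groups of $\CStr(M,\xi)$ in degrees $x(u)$ and $x(u)+1$ contain formally trivial elements of infinite order. If $b_1(M)\geq2$, then $\Cont(M,\xi)$ has infinitely many non-zero rational homotopy groups.
\end{theorem}

By Agol's theorem \cite{Ago13}, every closed hyperbolic $3$-manifold has a finite cover to which all of the above applies.

\begin{remark}
Our results are lower bounds: we do not determine the whole homotopy type of $\CStr(M,\xi)$. We do not know whether $\Theta$ is a weak homotopy equivalence onto $\CStr(M,\xi)$ when $M$ is hyperbolic with $b_1(M)=1$. Our argument also does not apply to norm-minimizing surfaces that are not fibers.
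\end{remark}

\subsection{The linking method}

The proof is four-dimensional. The manifold $F\times\NS^1$ bounds a Stein surface that contains no closed curves and compactifies to a ruled surface. A loop of contact structures can be inserted as a pseudoconvex collar, and the result still contains no closed curves. McDuff's theorem on ruled surfaces shows that a family of such almost complex structures can be contracted, up to diffeomorphism. Holomorphic curves of genus $g$ appear during the contraction, in codimension $2g-2$, and their framed bordism class is an invariant of the family. For quadratic deformations we identify it with the class of the Gauss map. A cut-off argument in the infinite cyclic cover then carries the conclusion from $F\times\NS^1$ to arbitrary monodromy.

Counting curves of negative expected dimension in families goes back to Kronheimer \cite{Kro98}, L\^e and Ono \cite{LO07} and Bu\c{s}e \cite{Bus05}. Our contraction is a relative version of McDuff's description of symplectomorphism groups of ruled surfaces with large base \cite[Proposition 1.1]{McD01}. Eliashberg \cite{Eli96} used holomorphic spheres in a compactified filling to study the contact structures on the $3$-torus.

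\subsection{Outline}

Section \ref{sec:quadratic} determines the homotopy type of the space of quadratic deformations. Section \ref{sec:stein} constructs the Stein filling and shows that pseudoconvex collars can be tamed. Section \ref{sec:linking} develops the linking method. In Section \ref{sec:product} we define the invariant on $F\times\NS^1$ and compute it. Theorem \ref{thm:main} is proved in Section \ref{sec:fibered}, and Theorems \ref{thm:cont} and \ref{thm:cone} in Section \ref{sec:applications}.

\medskip
\textbf{Notation and conventions.}
Contact structures are positive and cooriented, and function spaces carry the $C^\infty$ topology. The surface $F$ is closed, connected and oriented, of genus $g\geq2$, with a positive area form $\sigma$. Fibered $3$-manifolds are oriented by $dt\wedge\sigma$. Families over compact manifolds are assumed to be smooth. A condition imposed on a family ``near'' a set holds on a neighborhood that does not depend on the parameter. We write $\pi^s_m$ for the $m$-th stable homotopy group of spheres, which is the bordism group of stably framed $m$-manifolds and is zero for $m<0$. A family of contactomorphisms is \emph{formally trivial} if it is null-homotopic in the homotopy fiber of the map $\varphi\mapsto\varphi_*\xi$ from $\Diff(M)$ to the space of plane fields.

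\section{Quadratic deformations of a fibration}\label{sec:quadratic}

In this section $N\to B$ is a fibration with fiber $F$ over a circle or a line.

\subsection{The Gauss map}

Let $\QQ_0(N)\supseteq\QQ(N)$ be the larger space in which $\Omega_\eps$ is only required to be positive for $\eps=0$. Write $\alpha_\eps=dt+\eps\beta+\eps^2\lambda+O(\eps^3)$. Then $\alpha\in\QQ_0(N)$ if and only if
\begin{equation}\label{eq:jet}
dt\wedge d\beta=0\qquad\text{and}\qquad\Omega_0=dt\wedge d\lambda+\beta\wedge d\beta>0 .
\end{equation}
The first condition says that the restriction $\beta_t$ of $\beta$ to each fiber is closed. Put $c(t)=[\beta_t]$. In a local trivialization, $\beta=\beta_t+b\,dt$ and $\beta\wedge d\beta=dt\wedge(\dot\beta_t-d_Fb)\wedge\beta_t$. Integrating $\Omega_0$ over the fiber gives
\begin{equation}\label{eq:positive}
\langle\dot c,c\rangle>0,
\end{equation}
where $\langle\cdot,\cdot\rangle$ is the intersection form. In particular $c$ lies in the space $\Gamma(N)$ of nowhere vanishing sections of the bundle with fibers $H^1(F_t;\R)$. This bundle is trivial because $\operatorname{Sp}(2g,\R)$ is connected. So $\Gamma(N)\simeq L\NS^{2g-1}$ when $B$ is a circle.

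Consider a based family $\alpha^k$, $k\in\NS^n$. Suppose that its Gauss map does not depend on $k$ at some point of $B$, if $B$ is a circle, or outside a compact interval, if $B$ is a line. It then defines an element of $\pi_n(\Omega\NS^{2g-1})=\pi_{n+1}(\NS^{2g-1})$. We call the image of this element in $\pi^s_{n-2g+2}$ the \emph{stable Gauss class} of the family.

For a function $s:B\to(0,1]$, define $s\cdot\alpha$ by $(s\cdot\alpha)_\eps=\alpha_{s(t)\eps}$. Since $\alpha_\eps\wedge dt=\eps\,\beta\wedge dt+O(\eps^2)$ and $\partial_\eps\alpha_\eps=\beta+O(\eps)$, we have $\alpha_\eps\wedge dt\wedge\partial_\eps\alpha_\eps=\eps^2\Xi_\eps$ for a smooth family of $3$-forms $\Xi_\eps$. Therefore
\begin{equation}\label{eq:rescale}
(s\cdot\alpha)_\eps\wedge d(s\cdot\alpha)_\eps=(s\eps)^2\,(\Omega_{s\eps}+\eps\,\dot s\,\Xi_{s\eps}).
\end{equation}
Thus $s\cdot\alpha\in\QQ_0(N)$. Constant functions $s$ preserve $\QQ(N)$. If $N$ is compact, a small constant $s$ moves any given compact subset of $\QQ_0(N)$ into $\QQ(N)$, so the inclusion $\QQ(N)\subseteq\QQ_0(N)$ is a weak homotopy equivalence.

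\subsection{The homotopy type of the space of quadratic deformations}

The main step in the next lemma is a case of Gromov's $h$-principle for curves transverse to a contact structure \cite{Gro86}. We give the direct proof.

\begin{lemma}\label{lem:hprinciple}
Let $K$ be a compact manifold and let $A\subseteq K\times B$ be a closed set whose complement is relatively compact. Suppose that a $K$-family of elements of $\QQ_0$ is given over a neighborhood of $A$, and that its Gauss map extends to a nowhere vanishing section $c$ over $K\times B$. Then the family extends from a smaller neighborhood of $A$ to $K\times B$, with Gauss map homotopic to $c$ relative to $A$.

In particular, if $B$ is a circle, the Gauss map $\QQ(N)\to\Gamma(N)\simeq L\NS^{2g-1}$ is a weak homotopy equivalence, and $\QQ(N)$ is simply connected.
\end{lemma}

\begin{proof}
We first arrange \eqref{eq:positive}. Trivialize the bundle as $\C^g$, with $\langle u,v\rangle=\im(\bar u\cdot v)$. In this trivialization $\dot c$ differs from $\partial_tc$ by a term of order zero. Choose a function $a\geq0$ on $K\times B$ that vanishes near $A$ and satisfies $\langle\dot c,c\rangle+(g-1)a^2>0$ everywhere. Let $p_m$ be the orthogonal projection of the $m$-th basis vector to the complex hyperplane $c^\perp$. Note that $\sum_m|p_m|^2=g-1$. Replace $c$ by
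\[
c+\nu^{-1/2}a\,e^{-i\nu t}p_m ,
\]
where $\nu$ is large and, if $B$ is a circle, $e^{-i\nu t}$ is periodic. Since $p_m\perp c$, this adds $a^2|p_m|^2+O(\nu^{-1/2})$ to $\langle\dot c,c\rangle$, and it moves $c$ by $O(\nu^{-1/2})$. Do this successively for $m=1,\dots,g$, choosing a new $\nu$ each time. The resulting section satisfies \eqref{eq:positive}, is $C^0$-close to the original one, and is unchanged near $A$.

Next choose a fiberwise closed form $\beta$ with class $c$. By \eqref{eq:positive}, the form $\beta\wedge d\beta$ has positive integral along each fiber. Fiberwise Hodge theory then gives a form $\lambda$ that satisfies \eqref{eq:jet}. The conditions on $\beta$, then on $\lambda$, and finally on the arbitrary $O(\eps^3)$ term, are preserved by convex combinations whose coefficients depend on $(k,t)$. So all three can be chosen to agree with the given ones near $A$.

The last assertion follows by taking $K=\D^n$ and $A=\partial\D^n\times B$. The space $L\NS^{2g-1}$ is simply connected because $2g-1\geq3$.
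\end{proof}

\section{A Stein filling of $F\times\NS^1$ and its compactification}\label{sec:stein}

Put $Y=F\times\R/2\pi\Z$ and $Z=F\times\C\mathrm{P}^1$. Let $w=|w|e^{it}$ be the coordinate on $\C\subset\C\mathrm P^1$, let $F_\infty=\{w=\infty\}$, and let $\pr:Z\to F$ be the projection. For an almost complex structure $J$ we set $d^c\varphi=-\frac12\,d\varphi\circ J=\im\partial\varphi$. Inequalities between $2$-forms refer to their values on pairs $(v,Jv)$. We call $J$ \emph{tame} if there is a symplectic form $\omega>0$. A compact family of tame structures is tamed by a smooth family of forms, by convexity.

\subsection{The model}

Fix a complex structure $j$ on $F$. Let $\eta(x,w)$ be a $(0,1)$-form on $F$ that depends on $w$. Denote by $J_\eta$ the almost complex structure on $F\times\C$ whose $(1,0)$-forms are spanned by those of $F$ and by $dw-\eta$. The projection $\pr$ is $J_\eta$-holomorphic, and the graph of $u:F\to\C$ is $J_\eta$-holomorphic if and only if $\bar\partial u=\eta(x,u)$. We have $\partial|w|^2=\bar w(dw-\eta)+w\bar\eta$, so
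\begin{equation}\label{eq:dc}
d^c|w|^2=|w|^2dt-2\im(\bar w\,\eta).
\end{equation}

\begin{definition}
A \emph{model} is a triple $\mu=(j,\phi,\kappa)$, where $\phi$ is a holomorphic $1$-form on $(F,j)$ and $\kappa:F\to(-\frac12,\frac12)$ satisfies $i\phi\wedge\bar\phi+dd^c\kappa>0$. We set $J_\mu=J_{\bar\phi}$ and $\rho=|w|^2+\kappa$.
\end{definition}

The inequality forces $\phi\neq0$. For every $\phi\neq0$ the set of suitable $\kappa$ is convex and non-empty: take a small multiple of a solution of $dd^c\kappa_0=m\sigma-i\phi\wedge\bar\phi$, for the appropriate constant $m>0$. Hence the space of models is path-connected.

Locally write $\phi=d\Phi$. Then $W=w-\bar\Phi$ is a $J_\mu$-holomorphic function, so $J_\mu$ is integrable. In the coordinate $v=1/w$, the form $dw-\bar\phi$ is proportional to $dv+v^2\bar\phi$. So $J_\mu$ extends to $Z$, and along the complex curve $F_\infty$ it agrees with the product structure. From $w=W+\bar\Phi$ we get
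\begin{equation}\label{eq:levi}
dd^c|w|^2=i\,dW\wedge d\bar W+i\phi\wedge\bar\phi .
\end{equation}
Thus $\rho$ is strictly plurisubharmonic, and $(F\times\C,J_\mu)$ is Stein. Affine bundles of this kind are classical; see \cite{Ued82}.

We identify the levels $\{\rho=s\}$, $s\geq1$, with $Y$ by the coordinates $(x,t)$. By \eqref{eq:dc}, the contact structure on $\{\rho=\eps^{-2}\}$ is the kernel of
\[
\alpha^\mu_\eps=dt+\frac{2\eps}{\sqrt{1-\eps^2\kappa}}\,\im(e^{it}\phi)+\frac{\eps^2}{1-\eps^2\kappa}\,d^c\kappa .
\]
For this family $\beta_t=2\im(e^{it}\phi)$ and $\Omega_0=dt\wedge(dd^c\kappa+2i\phi\wedge\bar\phi)>0$. Hence $\alpha^\mu\in\QQ(Y)$. For $0<\eps\leq1$ the triple $\eps\mu=(j,\eps\phi,\eps^2\kappa)$ is again a model, and $\alpha^{\eps\mu}=\eps\cdot\alpha^\mu$.

\subsection{Pseudoconvex collars}

A level $\Sigma$ of $\rho$ is \emph{strictly $J$-convex} if $dd^c\rho>0$ on $T\Sigma\cap JT\Sigma$. This plane field is then a contact structure. Let $\CA_\mu$ be the space of almost complex structures $J$ on $Z$ such that
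\begin{itemize}
\item $J=J_\mu$ on $\{\rho\geq2\}\cup F_\infty$,
\item the levels $\{\rho=s\}$, $1\leq s\leq2$, are strictly $J$-convex, and
\item $J=J_\eta$ on $\{\rho\leq1\}$, for some $\eta$.
\end{itemize}
Every $J\in\CA_\mu$ induces a path of contact structures on $Y$, parametrized by $s\in[1,2]$.

\begin{lemma}\label{lem:collar}
Consider a compact family of almost complex structures, defined near $\{\rho\leq1\}\cup\{\rho\geq2\}$, for which the levels $1$ and $2$ are strictly convex. Every family of paths in $\CStr(Y)$ that joins the contact structures on these two levels is homotopic, relative to the endpoints, to the family induced by an extension with strictly convex levels. If such an extension is already given near a closed set of parameters, it can be kept near that set.
\end{lemma}

\begin{proof}
After a homotopy, the paths $\xi_s=\ker\alpha_s$ are smooth and agree near $s=1,2$ with those induced by the given structures. An extension that induces $\xi_s$ is determined at each point by a complex structure on $\xi_s$ that is positive for $d\alpha_s$, and by the vector $J\partial_s$, which is subject only to $\alpha_s(J\partial_s)>0$. So the extensions are the sections of a bundle with contractible fibers.
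\end{proof}

The next result is the reason for choosing this model. It allows arbitrarily long collars without changing the compactification.

\begin{proposition}\label{prop:tame}
Every $J\in\CA_\mu$ is tame. Every non-constant closed $J$-holomorphic curve in $F\times\C$ lies in $\{\rho<1\}$. There is no such curve if $J=J_\mu$ on $\{\rho\leq1\}$.
\end{proposition}

\begin{proof}
For some $\nu>0$ all levels $s\geq1-\nu$ are strictly convex. For large $A$ we then have $dd^c\rho+A\,d\rho\wedge d^c\rho>0$ on $\{\rho\geq1-\nu\}$. Let $\chi$ vanish for $s\leq1-\nu$ and have derivative $\chi'(s)=\exp\big(As-(s-1+\nu)^{-1}\big)$ for $s>1-\nu$. Since $\chi''\geq A\chi'$, the form $dd^c\chi(\rho)$ is non-negative on $F\times\C$ and positive on $\{\rho>1-\nu\}$. By Stokes' theorem a non-constant closed curve avoids the latter set. The same argument with $\rho$ in place of $\chi(\rho)$ gives the last assertion.

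Let $\omega_0$ be the sum of an area form of $\C\mathrm P^1$ and a large multiple of $\pr^*\sigma$. It tames $J_\mu$ on $Z$, and it tames $J$ on $\{\rho\leq1\}$, because in both cases $\pr$ is holomorphic and $\omega_0$ is positive on its fibers. For large $\Lambda$, the form $\omega_0+dd^c(\Lambda\chi(\rho))$ therefore tames $J$ on $F\times\C$. It remains to modify the potential on $\{|w|\geq2\}$, where $J=J_\mu$, so that the form extends over $F_\infty$.

Write $r=|w|$. Choose $\delta>0$ with $\delta\,i\phi\wedge\bar\phi\leq\frac12\omega_0$, and for $a>0$ set
\[
\psi(r)=\delta a^2\operatorname{arcsinh}(r/a).
\]
For a tangent vector $X$, put $P=e^{-it}dW(X)$ and $Q=e^{it}\phi(X)$. We have $\partial r^2=\bar w\,dW+w\phi$. Together with \eqref{eq:levi}, this shows that the Levi form of $\psi$ at $X$ is
\[
\frac{\psi'}{4r}|P-Q|^2+\frac{\psi''}{4}|P+Q|^2=\frac{\psi'}{4r}\big(|P-Q|^2-\theta|P+Q|^2\big),\qquad\theta=\frac{r^2}{r^2+a^2}.
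\]
The minimum over $P$ of the expression in parentheses is $-\frac{4\theta}{1-\theta}|Q|^2=-\frac{4r^2}{a^2}|Q|^2$. So the Levi form is at least $-a^{-2}r\psi'|Q|^2\geq-\delta|Q|^2$. Hence $dd^c\psi\geq-\frac12\omega_0$, for every $a$.

As $a\to\infty$ we have $\psi(3)-\psi(2)\to\infty$. So we can choose $a$ and a constant $b$ such that $\psi+b<\Lambda\chi(\rho)$ on $\{r=2\}$ and $\psi+b>\Lambda\chi(\rho)$ on $\{r=3\}$. Let $\varphi$ equal $\Lambda\chi(\rho)$ for $r\leq2$, equal $\psi+b$ for $r\geq3$, and be a regularized maximum of the two in between. Then $dd^c\varphi\geq-\frac12\omega_0$ on $\{r\geq2\}$.

Finally, $\psi$ is the sum of a multiple of $\log r^2$ and a smooth function of $|v|^2$. By \eqref{eq:dc}, $dd^c\log r^2=2\,d\im(\bar v\phi)$. So $dd^c\varphi$ extends smoothly over $F_\infty$, the inequality persists there, and $\omega_0+dd^c\varphi$ tames $J$ on $Z$.
\end{proof}

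\section{The linking method}\label{sec:linking}

\subsection{McDuff's theorem}

Let $S\in H_2(Z)$ be the class of a fiber of $\pr$. We use the following result \cite{McD90}; see also \cite{Wen18}. No genericity is needed and there are no singular fibers, because $S$ generates $\pi_2(Z)$.

\begin{theorem}[McDuff]\label{thm:mcduff}
Let $J$ be a tame almost complex structure on $Z$ with an embedded holomorphic sphere in the class $S$. Then the $J$-holomorphic spheres in this class are the fibers of a smooth fibration of $Z$. The fibration persists, and varies smoothly, under smooth deformations of $J$ through tame structures.
\end{theorem}

We call $J$ \emph{admissible} for $\mu$ if it satisfies the hypotheses of Theorem \ref{thm:mcduff} and equals $J_\mu$ near $F_\infty$. By Proposition \ref{prop:tame}, the path component of $J_\mu$ in $\CA_\mu$ consists of admissible structures. The group $\CG$ of diffeomorphisms of $Z$ that are the identity near $F_\infty$ acts on the admissible structures.

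\subsection{Counting horizontal curves}

Fix a smooth family $\mathcal T$ of complex structures on $F$ that projects diffeomorphically to Teichm\"uller space \cite{EE69}. Let $\mathcal B$ be the Hilbert manifold of pairs $(j',u)$, where $j'\in\mathcal T$ and $u:F\to F\times\C$ is a map of class $W^{3,2}$ homotopic to the inclusion of $F\times\{0\}$. Since $F$ is aspherical and $\pi_1(F)$ has trivial center, $\mathcal B$ is contractible. A \emph{horizontal curve} of $J$ is a pair $(j',u)\in\mathcal B$ such that $u$ is $(j',J)$-holomorphic. The horizontal curves are the zeros of a smooth Fredholm section over $\mathcal B$, of index $2-2g$.

\begin{lemma}\label{lem:compact}
The horizontal curves of a compact family of admissible structures form a compact set. The model may vary in the family.
\end{lemma}

\begin{proof}
There is an $R$ such that each structure equals its model on $\{\rho\geq R\}$. By the maximum principle the curves lie in $\{\rho\leq R\}$. They are homologous, so their areas are bounded and Gromov compactness applies \cite{Gro85}. No sphere bubbles off, because $F\times\C$ is aspherical. No essential circle is pinched, because the maps are injective on $\pi_1$. So every sequence has a subsequence that converges smoothly after reparametrization. All the maps are homotopic to the inclusion, so the mapping classes of the reparametrizations are eventually constant, and we may take them to be trivial.
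\end{proof}

Recall that a Fredholm section with compact zero set and trivialized index bundle determines a framed bordism class \cite{ElT70}. It is represented by the zero set of a small generic perturbation of any finite-dimensional reduction, and it is invariant under homotopies with compact zero set.

Now let $J_b$, $b\in\D^n$, be a family of admissible structures with no horizontal curves over $\partial\D^n$. The index bundle has its usual orientation, obtained by deforming to complex-linear operators. Since $\D^n\times\mathcal B$ is contractible, the bundle has a unique homotopy class of trivializations compatible with this orientation. We obtain a class
\[
\#(J_b)\in\pi^s_{n-2g+2}.
\]
It does not depend on $\mathcal T$, since the possible choices form a connected space. The uniqueness of the trivialization gives the following properties.
\begin{itemize}
\item[(a)] The class is invariant under homotopies with no horizontal curves over $\partial\D^n$, and it is additive under boundary connected sums.
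\item[(b)] It does not change if $J_b$ is replaced by $\Psi_b^*J_b$, for a family $\Psi:\D^n\to\CG$.
\item[(c)] Suppose that a family over $\D^{n+1}$ has no horizontal curves over the equator of $\partial\D^{n+1}$. Then the two hemispheres, with the boundary orientation, have opposite classes.
\end{itemize}

\subsection{Straightening families of ruled surfaces}

\begin{theorem}\label{thm:straighten}
Let $E\to K$ be a smooth bundle over a compact manifold, with fiber $Z$ and structure group $\CG$. Let $J_k$ be a fiberwise almost complex structure that is admissible for a smooth family of models $\mu(k)$. Then $E$ has a trivialization as a $\CG$-bundle in which $J_k$ is homotopic to $J_{\mu(k)}$ through structures admissible for $\mu(k)$.
\end{theorem}

\begin{proof}
Choose taming forms $\omega_k$. By positivity of intersections, each sphere given by Theorem \ref{thm:mcduff} meets $F_\infty$ exactly once, and transversely. So we get a smooth family of sphere bundles $p_k:E_k\to F_\infty=F$ with $J_k$-complex fibers.

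We first make $p_k$ equal to $\pr$ near $F_\infty$. Using a metric on $F$, write $p_k(x,v)=\exp_x h_k(x,v)$ for small $v=1/w$, where $h_k(x,0)=0$. Along $F_\infty$ the differential of $p_k$ is a projection along a complex line. So it has the form $dx+A\,dv$, with $A$ complex-linear. For small $\delta>0$, choose a function $\vartheta$ with values in $[0,1]$ that vanishes near $0$, equals $1$ on $[\delta,\infty)$ and satisfies $|r\vartheta'(r)|\leq\delta$. Replace $h_k$ by $\vartheta(|v|)h_k$. On $\{|v|\leq\delta\}$ the differential of the new map is $dx+\vartheta A\,dv+O(\delta)$, so it is close to a complex-linear surjection. Hence the new map is a submersion and $\omega_k$ is positive on its fibers. The same holds while $\vartheta$ is deformed linearly to $1$, so the fibers are still spheres.

Now $E\to K\times F$ is a sphere bundle that is trivialized near the section at infinity. The group of diffeomorphisms of the disk relative to its boundary is contractible \cite{Sma59}, so this trivialization extends. We thus identify $E$ with $K\times Z$ as a $\CG$-bundle, in such a way that each $\omega_k$ is positive on the fibers of $\pr$.

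If a $2$-form $\omega$ is positive on these fibers, then $\omega\wedge\pr^*\sigma$ is a positive volume form, and $(\omega+s\pr^*\sigma)^2=\omega^2+2s\,\omega\wedge\pr^*\sigma$. Let $\omega_0$ be a form that tames all the $J_{\mu(k)}$. For large $C$, the forms
\[
\omega_k+s\pr^*\sigma\quad(0\leq s\leq C),\qquad (1-r)\omega_k+r\omega_0+C\pr^*\sigma\quad(0\leq r\leq1)
\]
are therefore symplectic. All of them tame $J_{\mu(k)}$ near $F_\infty$, and the last one tames it everywhere. The complex structures tamed by a linear symplectic form make up a contractible space. So this path of forms is covered by a homotopy from $J_k$ to $J_{\mu(k)}$ that is constant near $F_\infty$. It consists of admissible structures by Theorem \ref{thm:mcduff}.
\end{proof}

\subsection{The linking class}

Let $n\geq2$. Let $J_k$, $k\in\NS^{n-1}$, be a family of admissible structures for a fixed model, with no horizontal curves. A \emph{spanning disk} consists of a family $\Psi:\NS^{n-1}\to\CG$ and an extension of $\Psi_k^*J_k$ to an admissible family over $\D^n$. Spanning disks exist by Theorem \ref{thm:straighten}.

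\begin{proposition}\label{prop:linking}
The class $\#$ of a spanning disk depends only on the family $J_k$. The resulting \emph{linking class} $\lk(J_k)\in\pi^s_{n-2g+2}$ is invariant under homotopies through admissible structures with no horizontal curves, during which the model may vary. It is additive on based families.
\end{proposition}

\begin{proof}
Two spanning disks glue to a $\CG$-bundle over $\NS^n$ with a fiberwise admissible structure. By Theorem \ref{thm:straighten} this is isomorphic to a family on $\NS^n\times Z$ that extends over $\D^{n+1}$. By (b) and (c), the two disks have the same class.

Given a homotopy, apply Theorem \ref{thm:straighten} over $\NS^{n-1}\times[0,1]$. This yields a path of spanning disks, and (a) applies. For additivity, compose $\Psi$ and the disk with a fixed element of $\CG$, so that $\Psi$ is the identity at the base point. The boundary connected sum of two such spanning disks is a spanning disk for the sum of the families.
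\end{proof}

\section{The invariant on $F\times\NS^1$}\label{sec:product}

\subsection{Statement and construction}

\begin{theorem}\label{thm:product}
For $n\geq2$ and $z\in\QQ(Y)$ there are homomorphisms
\[
I_z:\pi_n(\CStr(Y),\Theta(z))\longrightarrow\pi^s_{n-2g+2}
\]
with the following properties.
\begin{itemize}
\item[(i)] They are compatible with changes of base point along paths in $\QQ(Y)$.
\item[(ii)] Let $h(x,t)=(f(x),t+t_0)$, where $f$ is an orientation-preserving diffeomorphism of $F$. Then $I_{h^*z}(h^*y)=I_z(y)$ for every $y$.
\item[(iii)] Let $z^b$ be a family in $\QQ(Y)$ based at $z$, whose Gauss map does not depend on $b$ at some point of the circle. Then $I_z(\Theta(z^b))$ is the stable Gauss class of the family, up to sign.
\end{itemize}
\end{theorem}

\begin{proof}[Construction, and proof of (i) and (ii)]
First let $z=\alpha^\mu$. Represent a class $y$ by a based $\NS^{n-1}$-family of loops. Follow each loop by the path induced by $J_\mu$ on the levels $1\leq s\leq2$. By Lemma \ref{lem:collar}, these paths are induced by a family $J_k\in\CA_\mu$, based at $J_\mu$, that equals $J_\mu$ on $\{\rho\leq1\}$. By the same lemma, this family is unique up to homotopy, and the construction respects sums. By Proposition \ref{prop:tame} the $J_k$ are admissible and have no horizontal curves. We set $I_\mu(y)=\lk(J_k)$.

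By Proposition \ref{prop:linking}, $I_\mu$ is a homomorphism, and it is compatible with the change of base point along any path of models. For general $z$, we transport the base point to $\Theta(\alpha^\mu)$ along a path in $\QQ(Y)$ and apply $I_\mu$. The space $\QQ(Y)$ is simply connected and the space of models is path-connected. So the result depends neither on the path nor on $\mu$, and (i) holds.

The diffeomorphism $(x,w)\mapsto(f(x),e^{it_0}w)$ of $Z$ pulls back $J_\mu$, $\rho$ and $\alpha^\mu$ to the corresponding objects for the model $(f^*j,e^{it_0}f^*\phi,f^*\kappa)$. It normalizes $\CG$, and it takes horizontal curves to horizontal curves after reparametrizing them by $f$. It also respects the orientation of the index bundle, and hence its trivialization. This gives (ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:product}(iii)}

By (i) and Lemma \ref{lem:hprinciple}, we may assume the following. The parameter is $b=(k,r)\in D=\D^{n-1}\times[0,1]$. We have $z^b=\alpha^\mu$ for $b$ near $\partial D$. The Gauss map $c^b(t)=[\beta^b_t]$ does not depend on $b$ at $t=0$. By (i) we may also replace $z^b$ by $\eps\cdot z^b$, and $\mu$ by $\eps\mu$, with $\eps$ as small as we like. From now on $\rho=|w|^2+\eps^2\kappa$.

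\emph{Step 1: a spanning disk.} The form
\[
\zeta^b=\frac{z^b_\eps}{z^b_\eps(\partial_t)}-\alpha^\mu_\eps
\]
on $Y$ has no $dt$-component, and it vanishes for $b$ near $\partial D$. It equals $\eps(\beta^b_t-\beta^\mu_t)+O(\eps^2)$. Let $\vartheta$ be a function that vanishes near $0$ and equals $1$ on $[\frac12,\infty)$. For $w=|w|e^{it}$ set
\[
\eta^b(x,w)=\eps\bar\phi-i\,\vartheta(|w|)\,w\,\zeta^b(x,t)^{0,1}.
\]
We have $-2\im(-i|w|^2\zeta^{0,1})=|w|^2\zeta$ for every real $1$-form $\zeta$. So by \eqref{eq:dc}, the form $d^c\rho$ for $J_{\eta^b}$ restricts on $\{\rho=1\}$ to $|w|^2(\alpha^\mu_\eps+\zeta^b)$. Hence this level is strictly convex, with contact structure $\Theta(\eps\cdot z^b)$.

Consider the path $r'\mapsto\Theta(\eps\cdot z^{(k,r')})$, $r\leq r'\leq1$, followed by the path induced by $J_{\eps\mu}$. By Lemma \ref{lem:collar}, these paths give a family $J_b\in\CA_{\eps\mu}$ with $J_b=J_{\eta^b}$ on $\{\rho\leq1\}$. We can take $J_b=J_{\eps\mu}$ on all faces of $D$ except $\{r=0\}$. On that face, $J_b$ is the family used to define the invariant of $\Theta(\eps\cdot z^b)$. So $J_b$ is a spanning disk, and we have to compute $\#(J_b)$.

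\emph{Step 2: reduction to finite dimensions.} By Proposition \ref{prop:tame}, all horizontal curves lie in $\{\rho<1\}$, where $\pr$ is holomorphic. Choose $\mathcal T$ to contain $j$. The equation saying that $\pr\circ u$ is $(j',j)$-holomorphic has the single solution $(j',\pr\circ u)=(j,\Id)$. This solution is transverse, because $H^0(TF)=0$ and $T_j\mathcal T$ maps isomorphically to $H^{0,1}(TF)$. So the problem reduces to the equation
\[
\bar\partial u=\eta^b(x,u),\qquad u:F\to\C,
\]
for graphs contained in $\{\rho<1\}$.

Let $\Pi$ be the projection of $\Omega^{0,1}(F)$ onto the space $H^{0,1}\cong\C^g$ of antiholomorphic forms, along the image of $\bar\partial$. Write $u=w+u_0$, where $w$ is constant and $u_0$ has mean zero. The $C^1$-norm of $\eta^b$ on $\{|w|\leq2\}$ is $O(\eps)$. By the contraction principle, for $|w|\leq\frac32$ the equation
\[
\bar\partial u_0=(1-\Pi)\,\eta^b(x,w+u_0)
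\]
has a unique solution $u_0(b,w)$ with $|w+u_0|\leq2$. It is transverse, smooth in $(b,w)$, and of size $O(\eps)$. What remains is the equation $G_\eps(b,w)=0$, where
\[
G_\eps(b,w)=\eps^{-1}\,\Pi\,\eta^b(x,w+u_0(b,w))=G(b,w)+O(\eps)
\]
and
\[
G(b,w)=\bar\phi-i\,\vartheta(|w|)\,w\,\Pi(\beta^b_t-\beta^\mu_t)^{0,1}.
\]

\emph{Step 3: the boundary values.} For a closed real $1$-form $\beta$, the element $\Pi\beta^{0,1}$ depends only on $[\beta]$, and this defines an isomorphism $\iota:H^1(F;\R)\to H^{0,1}$ of real vector spaces. Since $(\beta^\mu_t)^{0,1}=ie^{-it}\bar\phi$, we get
\[
G(b,e^{it})=-ie^{it}\,\iota(c^b(t)),\qquad G(b,w)=\bar\phi\quad\text{for }b\in\partial D .
\]
In particular, there is a $\nu>0$ such that $G$ does not vanish where $\big||w|-1\big|\leq\nu$. For small $\eps$, the horizontal curves are therefore exactly the zeros of $G_\eps$ in the ball $D\times\{|w|\leq1-\nu\}$, and $G_\eps$ is a finite-dimensional reduction of the problem. This ball is contractible. So the evident trivializations of its tangent bundle and of $H^{0,1}$ give the canonical trivialization of the index bundle, up to sign. By the Pontryagin--Thom construction, $\#(J_b)$ is, up to sign, the stable class of
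\[
G:\partial\big(D\times\{|w|\leq1\}\big)\longrightarrow H^{0,1}\setminus\{0\}.
\]

This map is constant where $b\in\partial D$ or $w=1$. So it is adjoint to the family of based loops $t\mapsto-ie^{it}\iota(c^b(t))$, $0\leq t\leq2\pi$. The homotopy $-ie^{ist}\iota(c^b(t))$, $0\leq s\leq1$, removes the rotation through families of paths whose endpoints do not depend on $b$. Hence the class is the stable Gauss class of $z^b$, up to sign. \qed

\section{Fibered $3$-manifolds}\label{sec:fibered}

Write $M=(F\times\R)/\tau$, where $\tau(x,t)=(f(x),t+1)$. Lifts to $F\times\R$ are marked with a tilde.

\subsection{An invariant on the infinite cyclic cover}

Fix $\alpha^0\in\QQ(M)$ and put $\xi^0=\Theta(\alpha^0)$. Let $\mathfrak C_L$ be the space of contact structures on $F\times\R$ that equal $\tilde\xi^0$ for $|t|\geq L$, with base point $\tilde\xi^0$.

\begin{proposition}\label{prop:cover}
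For $n\geq2$ and $L>1$ there is a homomorphism $I:\pi_n(\mathfrak C_L)\to\pi^s_{n-2g+2}$ with the following properties.
\begin{itemize}
\item[(i)] Let $\alpha^k\in\QQ(F\times\R)$ be a based family that equals $\tilde\alpha^0$ for $|t|\geq L$. Then $I(\Theta(\alpha^k))$ is its stable Gauss class, up to sign.
\item[(ii)] If a family $y$ equals $\tilde\xi^0$ outside $\{-L\leq t\leq L-1\}$, then $I(\tau_*y)=I(y)$.
\end{itemize}
\end{proposition}

\begin{proof}
By \eqref{eq:rescale} and periodicity, there is a $c_0>0$ such that $s\cdot\tilde\alpha^0\in\QQ(F\times\R)$ whenever $|\dot s|\leq c_0$. Put $L'=L+3+2/c_0$ and $Y'=F\times\R/(2L'+4)\Z$. Theorem \ref{thm:product} applies to $Y'$ after rescaling $t$ and all the forms by the same constant.

A \emph{closure} is an element $\gamma\in\QQ_0(Y')$ that equals $\tilde\alpha^0$ near $\{|t|\leq L'\}$. Since $\NS^{2g-1}$ is simply connected, Lemma \ref{lem:hprinciple} shows that closures exist and that any two are joined by a path of closures. A \emph{profile} is a function $s$ on the circle, with values in $(0,1]$ and $|\dot s|\leq c_0$, that equals $1$ near $\{|t|\leq L\}$ and equals a constant $s_\infty$ near the complement of $\{|t|<L'\}$. Profiles form a convex set, and $s_\infty$ can be arbitrarily small. Call $(\gamma,s)$ \emph{good} if $s\cdot\gamma\in\QQ(Y')$. For given $\gamma$ this is only an upper bound on $s_\infty$, and one bound works for any compact family of closures. So good pairs exist, and they form a path-connected space.

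Given a good pair, extend each element of $\mathfrak C_L$ from $\{|t|\leq L\}$ to $Y'$ by $\Theta(s\cdot\gamma)$, and define $I$ by composing with $I_{s\cdot\gamma}$. By Theorem \ref{thm:product}(i), the result does not depend on the pair. Property (i) follows from Theorem \ref{thm:product}(iii).

For (ii), choose a good pair such that $\gamma=\tilde\alpha^0$ near $\{|t|\leq L'+1\}$, $s=1$ near $\{|t|\leq L+1\}$, and $s$ is constant near the complement of $\{|t|<L'-1\}$. Let $h$ be the diffeomorphism of $Y'$ induced by $\tau$. Since $\tau^*\tilde\alpha^0=\tilde\alpha^0$, the pair $(h^*\gamma,s\circ h)$ is also good. Moreover, $h$ pulls back the extension of $\tau_*y$ for the first pair to the extension of $y$ for the second. Now apply Theorem \ref{thm:product}(ii).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Represent $a$ by a family $\alpha^k\in\QQ(M)$, $k\in\D^n$, that equals $\alpha^0$ for $k$ near $\partial\D^n$. Put $\xi^k=\Theta(\alpha^k)$. In each part we first make some choices in $\QQ_0$. We then multiply all the deformations involved, including $\alpha^0$, by a small constant, so that they lie in $\QQ$. This affects neither $a$ nor the hypothesis $\Theta_*a=0$. Only then do we choose a null-homotopy.

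A based null-homotopy of $\xi^k$ gives, by Gray stability, isotopies $\psi^k_r$ of $M$, $r\in[0,1]$. They satisfy $\psi^k_0=\Id$ and $(\psi^k_1)^*\xi^k=\xi^0$, and they are constant for $k\in\partial\D^n$. Lift their generating vector fields to $F\times\R$, and let $C$ be an integer bounding the $t$-components of the lifts. For a function $\chi:\R\to[0,1]$, let $\psi^k_{\chi,r}$ be the flow of the lifted fields multiplied by $\chi(t)$. It changes $t$ by at most $C$. It is the identity where $\chi=0$. It agrees with $\tilde\psi^k_r$ at every point whose $t$-coordinate has a $C$-neighborhood on which $\chi=1$.

\begin{proof}[Proof of (i)]
We may assume $n\geq3$, since $\pi_2(\NS^{2g-1})=0$. Fix $k_0\in\partial\D^n$. By Lemma \ref{lem:hprinciple} there is a family $\hat\alpha^k$ on $F\times\R$, $k\in\D^n$, such that
\begin{itemize}
\item $\hat\alpha^k=\tilde\alpha^k$ for $t\leq0$,
\item $\hat\alpha^k=\tilde\alpha^0$ for $t\geq1$, and also for $k=k_0$.
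\end{itemize}
Indeed, the Gauss map extends over $0\leq t\leq1$ by contracting $\D^n$ linearly to $k_0$. For $k\in\partial\D^n$ we get a based $\NS^{n-1}$-family that equals $\tilde\alpha^0$ outside $\{0\leq t\leq1\}$. The contraction sweeps out $\D^n$ once, so the stable Gauss class of this family is the stabilization of $\pm a'$.

Now rescale and choose the isotopies. Let $\chi$ equal $1$ for $t\leq-1$ and $0$ for $t\geq0$. The contact structures
\[
(\psi^k_{\chi,1})^*\Theta(\hat\alpha^k),\qquad k\in\D^n,
\]
equal $\tilde\xi^0$ for $t\leq-1-C$ and for $t\geq1$. For $k\in\partial\D^n$ they equal $\Theta(\hat\alpha^k)$. So the $\NS^{n-1}$-family is null-homotopic in $\mathfrak C_{C+2}$. By Proposition \ref{prop:cover}(i), $a'$ is stably trivial.
\end{proof}

\begin{proof}[Proof of (ii)]
Since $a'=0$, Lemma \ref{lem:hprinciple} lets us assume that $\alpha^k=\alpha^0$ near the fiber $t=0$. Rescale and choose the isotopies. For integers $p<q$, let $\xi^k_{[p,q]}$ equal $\tilde\xi^k$ on $\{p\leq t\leq q\}$ and $\tilde\xi^0$ elsewhere.

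Fix an integer $q\geq4C+4$ and put $L=q+3$. Let $y_{[p,q']}\in\pi_n(\mathfrak C_L)$ denote the class of $\xi^k_{[p,q']}$. Combining families that differ from $\tilde\xi^0$ on disjoint sets gives the sum of their classes. Hence
\begin{equation}\label{eq:sum}
y_{[0,q+1]}=y_{[0,q]}+y_{[q,q+1]}.
\end{equation}

Let $\chi$ equal $1$ on $[0,q]$ and vanish outside $[-1,q+1]$. Then $(\psi^k_{\chi,r})^*\xi^k_{[0,q]}$, $r\in[0,1]$, is a based homotopy in $\mathfrak C_L$. At $r=1$ it equals $\tilde\xi^0$ outside the two disjoint sets $\{-1\leq t\leq C\}$ and $\{q-C\leq t\leq q+1\}$. Call the corresponding two families $E^-$ and $E^+$. Then
\[
y_{[0,q]}=E^-+E^+ .
\]
Repeat this on $[0,q+1]$, with a cut-off function that equals $\chi(t)$ for $t\leq q$ and $\chi(t-1)$ for $t\geq q$. The lower family depends only on the data on $\{t\leq2C\}$, so it is $E^-$ again. The upper family depends only on the data on $\{t\geq q+1-2C\}$, and these are the $\tau$-translates of the previous data. So
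\[
y_{[0,q+1]}=E^-+\tau_*E^+ .
\]
With \eqref{eq:sum}, this gives $y_{[q,q+1]}=\tau_*E^+-E^+$. By Proposition \ref{prop:cover}(ii), $I(y_{[q,q+1]})=0$. By Proposition \ref{prop:cover}(i), $I(y_{[q,q+1]})$ is the stabilization of $\pm a''$.
\end{proof}

By the Freudenthal suspension theorem, $\pi_m(\NS^{2g-1})$ is stable for $m\leq4g-4$. So (i) and (ii) show that $\Theta$ is injective on $\pi_n$ for $n\leq4g-5$. The only non-zero rational homotopy groups of $L\NS^{2g-1}$ are in degrees $2g-2$ and $2g-1$, and both lie in this range. This completes the proof of Theorem \ref{thm:main}. \qed

\section{Contactomorphism groups and the Thurston norm}\label{sec:applications}

\subsection{Proof of Theorem \ref{thm:cont}}

The manifold $M$ is Haken, so $\pi_n(\Diff(M))=0$ for $n\geq2$ \cite{Hat76,Hat83,Iva76}. Consider the Gray fibration
\[
\Cont(M,\xi)\cap\Diff_0(M)\longrightarrow\Diff_0(M)\longrightarrow\CStr(M,\xi).
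\]
Its connecting map $\pi_n(\CStr(M,\xi))\to\pi_{n-1}(\Cont(M,\xi))$ is injective for $n\geq2$, and its image consists of smoothly trivial classes. It takes classes that are trivial as families of plane fields to formally trivial classes.

The generator of $\pi_{2g-1}(\NS^{2g-1})$ has infinite order stably. For an odd prime $p$, the element $\alpha_1\in\pi_{2g+2p-4}(\NS^{2g-1})$ has order $p$ and is stably non-trivial \cite{Tod62}. Place each of these in either summand of $\pi_*(\QQ(M))$ and apply Theorem \ref{thm:main}. This proves (i).

By the Milnor--Moore theorem \cite{MM65}, the rational homology of the identity component of $\Cont(M,\xi)$ is the universal enveloping algebra of its rational homotopy Lie algebra. By (i), that Lie algebra has a non-zero element of even degree $2g-2$. The powers of this element are non-zero, by the Poincar\'e--Birkhoff--Witt theorem. This proves (ii).

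For (iii) we use the Mapping Theorem \cite[Theorem 28.6]{FHT01}. It states that if a map $X\to X'$ of simply connected spaces is injective on rational homotopy groups, then the rational Lusternik--Schnirelmann category of $X$ is at most that of $X'$. The rational cohomology of $L\NS^{2g-1}$ contains a polynomial algebra, so its rational category is infinite. The map $\Theta$ lifts to the universal cover of $\CStr(M,\xi)$, which therefore has infinite rational category as well. This is impossible for a cover of a finite-dimensional complex. \qed

\subsection{Proof of Theorem \ref{thm:cone}}

By Thurston \cite{Thu86}, the class $u$ is represented by a fibration with connected fiber $F_u$, of genus $g_u\geq2$, and $x(u)=2g_u-2$. Moreover, all the fibrations in the cone have the same Euler class. So $\langle e(\xi),[F_u]\rangle=2-2g_u$. Since $M$ is hyperbolic, the monodromy of this fibration is pseudo-Anosov. The theorem of Honda, Kazez and Mati\'c \cite{HKM03} states that such a manifold carries a unique tight contact structure with this Euler number, up to isotopy. The contact structures given by quadratic deformations of either fibration are tight \cite{ET98}, and they have this Euler number. So they all lie in $\CStr(M,\xi)$.

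Theorem \ref{thm:main}, applied to the fibration $u$, now gives the required elements in degrees $x(u)$ and $x(u)+1$. If $b_1(M)\geq2$, then $x$ is unbounded on the primitive classes of the cone. The last assertion follows from the Gray fibration. \qed

\end{document}
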